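\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ddim}{\mathrm{dim}_{\mathrm{diag}}}
\newcommand{\CAR}{M_{2^\infty}}
\newcommand{\Cs}{$\mathrm{C}^*$}
\newcommand{\Ca}{\mathcal C}

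\begin{document}

\title[Diagonals in the CAR algebra]{The classification problem for diagonals in the CAR algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Liao and Winter proposed to classify, by K-theoretic invariants, the Cantor spectrum diagonals of finite diagonal dimension in a simple nuclear \Cs-algebra. We show that this is impossible already for the CAR algebra. Its Cantor spectrum diagonals of diagonal dimension at most two cannot be classified by countable structures of any kind. Those of dimension one include a family which is as complicated as isomorphism of countable graphs, and on which every additive, stable, continuous and inner invariant functor to abelian groups is constant. If the spectrum is allowed to be one-dimensional, then conjugacy of diagonals of diagonal dimension one is a complete orbit equivalence relation, even with the spectrum fixed. It thus has the same complexity as isomorphism of all separable \Cs-algebras. On the way we prove that homeomorphism of one-dimensional continua is a complete orbit equivalence relation.
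\end{abstract}

\maketitle

\section*{Introduction}

\noindent
A diagonal $D$ in a \Cs-algebra $A$ is a way of writing $A$ in terms of free dynamics: by Kumjian's theorem \cite{Kum}, the pair $(D\subset A)$ is the same thing as a twisted principal \'etale groupoid. Classifying the diagonals of $A$ up to \emph{conjugacy}, i.e., up to automorphisms of $A$, therefore amounts to determining all free dynamical systems which give rise to $A$.

For the hyperfinite $\mathrm{II}_1$ factor the corresponding problem was solved by Connes, Feldman and Weiss \cite{CFW}: there is only one Cartan subalgebra. The closest \Cs-algebraic relative of that factor is the CAR algebra $\CAR$, and here uniqueness fails. Blackadar found a diagonal whose spectrum contains circles \cite{Bla}, and X.~Li found continuum many whose spectrum is the Menger curve \cite{Li}. This alone does not rule out a classification. Simple nuclear \Cs-algebras, too, only become classifiable in the presence of a regularity condition, namely finite nuclear dimension.

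In \cite{LLW}, K.~Li, Liao and Winter introduced the analogous condition for pairs, finite \emph{diagonal dimension}. They showed that the standard diagonal is the only one of dimension zero in $\CAR$, and they formulated two goals. The first was a uniqueness theorem for Cantor spectrum diagonals of finite diagonal dimension in $\CAR$. Kopsacheilis and Winter \cite{KW} have since shown that the dimension itself takes all possible values, so it has to be part of any invariant; see \cite{ES1} for related results on Cuntz algebras. The second goal was to classify the Cantor spectrum diagonals of finite diagonal dimension in a given simple nuclear \Cs-algebra by K-theoretic invariants. This has remained open, and it is among the motivations for the recent theorem that all classifiable \Cs-algebras have diagonals \cite{ES2}.
\bigskip

We show that there is no such classification. Our first result does not depend on what one means by K-theory. It applies to all invariants consisting of countably many countable groups, orders, maps between them, real numbers and so on, provided they are computed in a Borel fashion.

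\begin{mainthm}\label{A}
There are a separable Banach space $V$ and a Borel family $(D_f)_{f\in V}$ of Cantor spectrum diagonals in $\CAR$ with $\ddim(D_f\subset\CAR)\le 2$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item for each $f\in V$, the set of those $f'$ for which $D_{f'}$ is conjugate to $D_f$ is meagre,
\item every Borel conjugacy invariant with values in countable structures is constant, up to isomorphism, on a comeagre subset of $V$.
\end{enumerate}
In particular, Cantor spectrum diagonals of finite diagonal dimension in $\CAR$ are not classifiable by countable structures.
\end{mainthm}

The same holds in every unital \Cs-algebra which absorbs $\CAR$ and has a Cantor spectrum diagonal of finite diagonal dimension at all; see Corollary~\ref{cor:tensor}.

The diagonals in Theorem~\ref{A} are obtained by varying the twist on one groupoid. One might hope that a classification survives for untwisted groupoids, or in the lowest nontrivial dimension. Our second result, which involves no twists, shows that it does not. We call a functor from pairs to abelian groups \emph{K-theoretic} if it is additive, stable, continuous and invariant under inner automorphisms; see Definition~\ref{def:K}.

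\begin{mainthm}\label{B}
There is a Borel family $(D_K)_K$ of Cantor spectrum diagonals in $\CAR$ with $\ddim(D_K\subset\CAR)=1$, indexed by the infinite closed subsets of the Cantor set, such that
\begin{enumerate}[label=\rm(\roman*)]
\item $D_K$ and $D_{K'}$ are conjugate if and only if $K$ and $K'$ are homeomorphic,
\item every K-theoretic functor takes isomorphic values on all the pairs $(D_K\subset\CAR)$.
\end{enumerate}
\end{mainthm}

By a theorem of Camerlo and Gao \cite{CaG}, the relation in (i) is Borel bireducible with isomorphism of countable graphs, hence as complicated as a problem about countable structures can be.
\bigskip

Once the spectrum is no longer required to be a Cantor set, we can determine the complexity exactly. Conjugacy is induced by an action of the Polish group $\mathrm{Aut}(\CAR)$. Among all orbit equivalence relations of Polish group actions there are \emph{complete} ones, to which all others reduce. Examples are isomorphism of separable \Cs-algebras (Sabok \cite{Sab}) and homeomorphism of closed subsets of the Hilbert cube (Zielinski \cite{Zie}).

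\begin{mainthm}\label{C}
There is a Borel family $(E_K)_K$ of diagonals in $\CAR$ with $\ddim(E_K\subset\CAR)=1$, indexed by the nonempty closed subsets of the Hilbert cube and all having the same spectrum, such that $E_K$ and $E_{K'}$ are conjugate if and only if $K$ and $K'$ are homeomorphic.

Hence conjugacy of diagonals of diagonal dimension one in $\CAR$ is a complete orbit equivalence relation.
\end{mainthm}

So the problem jumps from a single class in dimension zero to the largest possible complexity in dimension one. The main obstacle in proving this is that diagonal dimension bounds the dimension of the spectrum, whereas the compact spaces in Zielinski's theorem are infinite-dimensional. Chang and Gao \cite{ChG} and Dud\'ak and Vejnar \cite{DV} showed that finite-dimensional continua are not classifiable by countable structures, but as far as we know it was open whether their homeomorphism relation is complete in any finite dimension. We settle this as well.

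\begin{mainthm}\label{D}
Homeomorphism of one-dimensional continua in $\R^3$ is a complete orbit equivalence relation.
\end{mainthm}

Let us indicate the methods and where they come from. Theorem~\ref{A} is proved in Section~\ref{sec:twists} by applying Hjorth's theory of turbulence \cite{Hj} to magnetic fields over a $\Z^2$-odometer. Turbulence was used for Cartan subalgebras of non-amenable $\mathrm{II}_1$ factors by Spaas \cite{Spa}. Unwanted K-theory is removed by means of flips in the connecting maps, in the spirit of \cite{Bla}. For Theorem~\ref{B}, in Section~\ref{sec:one}, the connecting maps stretch the orbits of an odometer, and $K$ is encoded in the ways of measuring speed along orbits. The ordered modules which govern this are modelled on the dimension groups used by Bratteli, Elliott and Herman to prescribe KMS states \cite{BEH}. In Section~\ref{sec:fans} we embed the Hilbert cube into the space of subfans of the Cantor fan in such a way that all partial homeomorphisms of the cube come from homeomorphisms of the fan. This may be viewed as a version with parameters of the uniqueness of the Lelek fan \cite{BO,Cha}, and it yields Theorem~\ref{D}. In Section~\ref{sec:complete} we feed the resulting continua into Goodearl's construction \cite{Goo} to obtain Theorem~\ref{C}.

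\setcounter{tocdepth}{1}
\tableofcontents

\section{Diagonal pairs}
\label{sec:pairs}

\noindent
In this section we fix terminology and collect the tools which are common to all three constructions.

By a \emph{pair} $(D\subset A)$ we mean a unital inclusion of separable \Cs-algebras in which $D$ is a \emph{diagonal}. That is, $D$ is maximal abelian and the image of a faithful conditional expectation, its pure states extend uniquely to $A$, and $A$ is generated by the \emph{normalisers}, i.e., the elements $a$ with $aDa^*\cup a^*Da\subset D$. It is a \emph{Cantor pair} if the spectrum of $D$ is a Cantor set. A $^*$-homomorphism between pairs is \emph{regular} if it maps the diagonal into the diagonal and normalisers to normalisers. Matrix algebras always carry their standard diagonals.

\begin{defn}[{\cite[Definition 2.1]{LLW}}]\label{def:ddim}
For $D\subset A$ abelian, $\ddim(D\subset A)\le d$ means that $\id_A$ is a point-norm limit of compositions
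\[
A\stackrel{\psi}{\longrightarrow}F^{(0)}\oplus\ldots\oplus F^{(d)}\stackrel{\varphi}{\longrightarrow}A
\]
of completely positive maps, where the $F^{(i)}$ are finite-dimensional \Cs-algebras with chosen diagonals, $\psi$ is contractive and maps $D$ into the diagonal, and each $\varphi|_{F^{(i)}}$ is contractive, has order zero and maps matrix units to normalisers of $D$.
\end{defn}

\begin{rems}\label{facts}
We will use the following known results.

(i) If a unital inclusion has diagonal dimension at most $d<\infty$, then $D$ is a diagonal, and both the nuclear dimension of $A$ and the covering dimension of the spectrum of $D$ are at most $d$; see \cite[Theorem 2.10, Remarks 2.2]{LLW}.

(ii) The bound $\ddim\le d$ passes to finite direct sums, matrix algebras, unitisations, and inductive limits with regular connecting maps. Finiteness of $\ddim$ passes to tensor products; see \cite[Theorem 3.1]{LLW}.

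(iii) A pair has diagonal dimension zero if and only if it is an inductive limit of finite-dimensional pairs with regular connecting maps \cite[Theorem 4.1]{LLW}.

(iv) A simple, separable, unital \Cs-algebra which has finite nuclear dimension, satisfies the UCT, has a unique tracial state, and has $(K_0,[1],K_1)\cong(\Z[\frac12],1,0)$ is isomorphic to $\CAR$. This is a special case of the classification theorem \cite{GLN,EGLN,TWW}. We only apply it to algebras built from type I algebras by inductive limits and crossed products by $\Z$, so the UCT will always hold.
\end{rems}

\begin{example}\label{BD}
Let $\Omega$ be the group of $2$-adic integers and let $B=C(\Omega)\rtimes\Z$ be the Bunce--Deddens algebra, generated by $C(\Omega)$ and a unitary $u$ with $u^*hu=h(\,\cdot+1)$. It is simple with a unique tracial state, $K_0(B)=\Z[\frac12]$ via the trace, and $K_1(B)=\Z[u]$. By \cite[Proposition 7.2]{LLW}, $\ddim(C(\Omega)\subset B)=1$. For each odd integer $q$ there is an injective endomorphism $\rho_q$ of $B$ with
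\[
\rho_q(h)=h(q^{-1}\,\cdot\,),\qquad \rho_q(u)=u^q .
\]
It maps the diagonal onto itself, so it is regular, as are its matrix amplifications. It induces the identity on $K_0$ and multiplication by $q$ on $K_1$, and $\rho_q\rho_{q'}=\rho_{qq'}$.
\end{example}

For a Cantor pair let $\Gamma(D\subset A)$ be its \emph{full group}, the group of homeomorphisms $g$ of the spectrum of $D$ for which there is a unitary normaliser $a$ with $a^*da=d\circ g$ for $d\in D$. Such an $a$ is determined by $g$ up to a unitary in $D$. Unitary normalisers at distance less than $1/2$ act in the same way on the projections of $D$, so the full group is countable.

\begin{lem}\label{lem:full}
Let $(D\subset A)$ be a Cantor pair. Let $\mathcal I$ be a set of normalising partial isometries with dense linear span which is closed under multiplication by projections of $D$, and under sums of elements with orthogonal sources and orthogonal ranges. Then every element of $\Gamma(D\subset A)$ is induced by a unitary in $\mathcal I$.
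\end{lem}

\begin{proof}
Let $a$ be a unitary normaliser and $\Phi$ the conditional expectation. For $w\in\mathcal I$ and $d\in D$ we have
\[
\Phi(w^*a)\,a^*da=\Phi(w^*da)=w^*dw\,\Phi(w^*a).
\]
So $a$ and $w$ induce the same map on the open support of $\Phi(w^*a)$. Since $\Phi(a^*a)=1$ and $\mathcal I$ has dense span, these open sets cover the spectrum. Choose a finite partition of unity by projections $p_j$ subordinate to the supports of $\Phi(w_j^*a)$, with $w_j\in\mathcal I$. Then $\sum_jw_jp_j$ is as required.
\end{proof}

An equivalence relation $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $r$ with $xEy\Leftrightarrow r(x)E'r(y)$. It is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures in some countable language. We refer to \cite{Gao} for background. Spaces of compact sets carry the Hausdorff metric, and sub-\Cs-algebras of $\CAR$ carry the Effros Borel structure.

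We will construct pairs abstractly and then move them into $\CAR$. Let us call a family of pairs $(D_z\subset A_z)$, indexed by a standard Borel space $Z$, \emph{Borel} if there are generating sequences $a^z=(a_n^z)_n$ of $A_z$ whose even terms generate $D_z$ and such that $z\mapsto\|p(a^z)\|$ is Borel for each $^*$-polynomial $p$ over $\mathbb Q+i\mathbb Q$.

\begin{lem}\label{lem:borel}
If the family is Borel and $A_z\cong\CAR$ for all $z$, then there are isomorphisms $\theta_z:A_z\to\CAR$ such that $z\mapsto\theta_z(D_z)$ is Borel.
\end{lem}

\begin{proof}
Consider the Borel set of those $(z,x)\in Z\times(\CAR)^\N$ for which $x$ generates $\CAR$ and $\|p(x)\|=\|p(a^z)\|$ for all $p$. The Polish group $\mathrm{Aut}(\CAR)$ acts on it, and the orbits are precisely the fibres of the projection onto $Z$. By Burgess' theorem (\cite{Bur}; see also \cite[Section 5.4]{Gao}), a Borel action of a Polish group whose orbits are the fibres of a Borel map has a Borel transversal. This transversal is the graph of a Borel map $z\mapsto x^z$. Put $\theta_z(a^z_n)=x^z_n$.
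\end{proof}

\section{Twists}
\label{sec:twists}

\noindent
In this section we prove Theorem~\ref{A}. We twist a $\Z^2$-odometer by a magnetic field $f$. Gauge transformations move $f$ turbulently, while the growth of the flux of $f$ through large squares is remembered by the pair up to countably many possibilities.

Let $X=\Omega^2$, on which $\Z^2=\Z e_1\oplus\Z e_2$ acts by translation. Let $V$ be the Banach space of all $f\in C(X,\R)$ with
\begin{equation}\label{eq:odd}
f(-1-x_1,x_2)=-f(x_1,x_2)=f(x_1,-1-x_2).
\end{equation}
For $f\in V$ let $B_f$ be the universal unital \Cs-algebra generated by $C(X)$ and unitaries $u_1,u_2$ with
\begin{equation}\label{eq:rel}
u_j^*hu_j=h(\,\cdot+e_j)\quad(h\in C(X)),\qquad u_2u_1=u_1u_2e^{if}.
\end{equation}
This is an iterated crossed product $(C(X)\rtimes\Z)\rtimes\Z$, and a twisted crossed product by a free, minimal, uniquely ergodic action of $\Z^2$. Hence it is simple and has a unique tracial state. The estimate below is a twisted instance of \cite[Theorem 5.4]{LLW}.

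\begin{lem}\label{lem:two}
$\ddim(C(X)\subset B_f)\le2$.
\end{lem}

\begin{proof}
Write $w_s=u_1^{s_1}u_2^{s_2}$ for $s\in\Z^2$. Let $N$ be a large power of $2$. For $l=0,1,2$ put $o_l=\lfloor lN/3\rfloor$ and $Z_l=(o_l,o_l)+NX$. The sets $Z_l+s$, $s\in[0,N)^2$, partition $X$, so
\[
C_l:=\mathrm{span}\{w_sC(Z_l)w_t^*\mid s,t\in[0,N)^2\}\cong M_{N^2}(C(Z_l)).
\]
Let $g_l(x)$ be the smaller of the distances in $\Z/N\Z$ from $x_1$ to $o_l$ and from $x_2$ to $o_l$. Each coordinate is within $N/7$ of at most one $o_l$, whence $\max_lg_l\ge N/7$. The functions $h_l=g_l(g_0^2+g_1^2+g_2^2)^{-1/2}$ therefore satisfy $\sum_lh_l^2=1$ and $\|[h_l,u_j]\|=O(1/N)$. So $\sum_lh_lbh_l\to b$ for all $b\in B_f$ as $N\to\infty$.

Let $b=w_rh$ with $h\in C(X)$, and let $p$ be the characteristic function of $\{g_l>\|r\|_\infty\}$. Then $h_lbph_l\in C_l$ and $\|(1-p)h_l\|\le7\|r\|_\infty/N$. It follows that $\mathrm{dist}(h_lbh_l,C_l)\to0$ for all $b\in B_f$.

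Given finitely many $b$, fix a large $N$ and choose subalgebras $F^{(l)}=M_{N^2}(\C^k)\subset C_l$, defined by clopen partitions of $Z_l$, which almost contain the elements $h_lbh_l$. Their matrix units normalise $C(X)$. Let $\Phi_l:B_f\to F^{(l)}$ be conditional expectations, which exist by Arveson's theorem. Since $\Phi_l(C(X))$ commutes with the diagonal of $F^{(l)}$, it is contained in it. Now take $\psi=\bigoplus_l\Phi_l(h_l\,\cdot\,h_l)$ and let $\varphi$ be the sum of the inclusions.
\end{proof}

The relations \eqref{eq:rel} give
\[
u_2u_1^*=u_1^*u_2e^{-if(\,\cdot\,-e_1)},\qquad u_2^*u_1=u_1u_2^*e^{-if(\,\cdot\,-e_2)}.
\]
By \eqref{eq:odd} there are thus commuting automorphisms $\beta_1,\beta_2$ of $B_f$ such that $\beta_j$ acts on $C(X)$ by $x_j\mapsto-x_j$, sends $u_j$ to $u_j^*$, and fixes the other unitary. Let $(D_f\subset A_f)$ be the inductive limit of the pairs $M_{4^n}(B_f)$ under the amplifications of
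\[
b\longmapsto\mathrm{diag}(b,\beta_1(b),\beta_2(b),\beta_1\beta_2(b)).
\]

\begin{prop}\label{prop:Af}
The $(D_f\subset A_f)$ form a Borel family of Cantor pairs of diagonal dimension at most two, and $A_f\cong\CAR$.
\end{prop}

\begin{proof}
The connecting maps are regular, so the dimension estimate follows from Lemma~\ref{lem:two}. The spectrum of $D_f$ is the product of $X$ with a Cantor set. Norms in matrices over $B_f$ can be computed in the representation on $\ell^2(\Z^2)$ given by an orbit, where the generators depend continuously on $f$. So the family is Borel.

The algebra $A_f$ is simple and has a unique tracial state, and by Remark~\ref{facts}(iv) it remains to compute its K-theory. Carry out the same construction over $X\times[0,1]$ with the function $(x,s)\mapsto sf(x)$. By naturality of the Pimsner--Voiculescu sequence, applied twice, and continuity of K-theory, the evaluations at $s=0$ and $s=1$ induce isomorphisms. We may therefore assume $f=0$. Then $B_0=B\otimes B$, and $\beta_j$ is $\rho_{-1}$ in the $j$th factor. By the K\"unneth formula, each connecting map acts as multiplication by $4$ on $K_0(B)\otimes K_0(B)=\Z[\frac12]$ and as zero on the other three summands.
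\end{proof}

Let $P$ be the Banach space of all $\theta\in C(X,\R)$ with $\theta(-x_1,x_2)=\theta(x_1,x_2)=-\theta(x_1,-1-x_2)$. Then $\partial\theta:=\theta(\,\cdot+e_1)-\theta$ defines a bounded linear map $\partial:P\to V$.

\begin{lem}\label{lem:gauge}
The range of $\partial$ is dense, and $(D_{f+\partial\theta}\subset A_{f+\partial\theta})\cong(D_f\subset A_f)$ for all $f\in V$ and $\theta\in P$.
\end{lem}

\begin{proof}
The locally constant functions are dense in $V$. Such a function $f$ has a period $N=2^n$ in $x_1$, and its sum over a period vanishes by \eqref{eq:odd}. So there is a unique $N$-periodic $\theta$ with $\theta(0,x_2)=0$ and $\theta(\,\cdot+e_1)-\theta=f$. By uniqueness and \eqref{eq:odd} it belongs to $P$.

For the second statement, note that $u_1$ and $u_2e^{i\theta}$ in $B_f$ satisfy \eqref{eq:rel} with $f+\partial\theta$ in place of $f$. This gives an isomorphism $B_{f+\partial\theta}\to B_f$ which fixes $C(X)$. The two symmetries of $\theta$ say that $u_2e^{i\theta}$ is fixed by $\beta_1$ and inverted by $\beta_2$. So the isomorphism commutes with the connecting maps.
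\end{proof}

\begin{prop}\label{prop:meagre}
Let $(D\subset A)$ be any Cantor pair. The set of those $f\in V$ for which there is a unital regular embedding $(C(X)\subset B_f)\to(D\subset A)$ is meagre.
\end{prop}

\begin{proof}
For $N\ge1$ define a seminorm on $V$ by
\[
|f|_N=\Big\|\sum\nolimits_{s\in[0,N)^2}f(\,\cdot+s)\Big\|.
\]
Since $|f|_N\le N^2\|f\|$ and $|\partial\theta|_N\le2N\|\theta\|$, Lemma~\ref{lem:gauge} gives
\begin{equation}\label{eq:small}
|f|_N=o(N^2)\quad\text{for each }f\in V.
\end{equation}
This is not uniform on the unit ball. Indeed, let $r_n(x)=\pm1$ according to the coefficient of $2^n$ in the binary expansion of $x\in\Omega$. The map $x\mapsto-1-x$ changes all digits, so $r_n\otimes r_n\in V$, and $|r_n\otimes r_n|_N=N^2$ for $N=2^n$.

For any sequence $(c_N)$ of reals and any $C\in\N$, the closed set
\begin{equation}\label{eq:nwd}
\{f\in V\mid c_N-CN\le|f|_N\le c_N+CN\text{ for all }N\}
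\end{equation}
is therefore nowhere dense: if it contained a closed ball of radius $\e$ around $f_0$, then $\e|f|_N\le2|f_0|_N+2CN$ whenever $\|f\|\le1$, and \eqref{eq:small} would be uniform. We show that countably many sets \eqref{eq:nwd} cover the set in question.

For each $g\in\Gamma(D\subset A)$ fix a unitary normaliser $a_g$ inducing it. Every unitary in $D$ is an exponential. So for each commuting pair $g_1,g_2$ in the full group we can fix a self-adjoint $\omega\in D$ with $a_{g_2}a_{g_1}=a_{g_1}a_{g_2}e^{i\omega}$.

If $\iota:B_f\to A$ is a unital regular embedding, then $\iota(u_j)=a_{g_j}e^{i\theta_j}$ for some commuting $g_1,g_2$ and self-adjoint $\theta_1,\theta_2\in D$. From \eqref{eq:rel} we get
\[
\iota(f)=\omega+2\pi m+(\theta_2\circ g_1-\theta_2)-(\theta_1\circ g_2-\theta_1)
\]
with $m\in D$ integer valued. Upon summing over a square the last two terms telescope. As $\iota$ is isometric,
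\[
|f|_N=\Big\|\sum\nolimits_{s\in[0,N)^2}(\omega+2\pi m)\circ g_1^{s_1}g_2^{s_2}\Big\|+O(N).
\]
There are only countably many triples $(g_1,g_2,m)$, and we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Proposition~\ref{prop:Af} and Lemma~\ref{lem:borel} we may regard the $D_f$ as a Borel family of diagonals in $\CAR$. Since $B_{f'}$ embeds regularly into $A_{f'}$, (i) follows from Proposition~\ref{prop:meagre}.

For (ii) we use Hjorth's theorem \cite[Theorem 3.18]{Hj}. A continuous action of a Polish group on a Polish space is \emph{turbulent} if all orbits are dense and meagre and all local orbits are somewhere dense. Here a local orbit consists of the points which can be reached from a given point, without leaving a given open neighbourhood of it, in finitely many steps taken from a given neighbourhood of the identity. The theorem says that for a turbulent action, every Borel map which sends points in the same orbit to isomorphic countable structures sends a comeagre set into one isomorphism class.

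Let $P$ act on $V$ by $f\mapsto f+\partial\theta$. By Lemma~\ref{lem:gauge} the orbits are dense and lie in conjugacy classes, so they are meagre by (i). Subdividing the segments from $f$ to $f+\partial\theta$ shows that each local orbit of $f$ contains the intersection of $f+\partial P$ with a ball around $f$. So the action is turbulent, and (ii) follows.
\end{proof}

\section{Dimension one}
\label{sec:one}

\noindent
We now prove Theorem~\ref{B}. To each $K$ we attach an ordered module over $\Z[t]$, and to the module an inductive system in which $t$ stands for stretching orbits by the factor $3$. The order will remember $K$, while K-theoretic functors only see the underlying module. We write $\N[t]$ for the polynomials with nonnegative integer coefficients.

Put
\[
\Lambda=\Z[\tfrac12,t,t^{-1},(1+t)^{-1}],\qquad\delta=\frac{32\,t(t-1)^2}{(1+t)^4}\in\Lambda,\qquad\Lambda'=\Lambda[\delta^{-1}].
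\]
The function $\delta$ is continuous and nonnegative on $[0,\infty]$, and it vanishes precisely at $0$, $1$ and $\infty$. The compact set $\Sigma=\{t>0\mid\delta(t)\ge1\}$ contains $3$, since $\delta(3)=3/2$.

For an infinite closed subset $K$ of the Cantor set define the $\Z[t]$-module
\[
H_K=\Lambda\oplus C(K,\Lambda'),
\]
where the second summand consists of the locally constant functions. Call $(p,f)\in H_K$ \emph{positive} if $p>0$ on $(0,\infty)$ and $f(k)>0$ on $\Sigma$ for all $k\in K$. Adding $(p^2+1,f^2+1)$ to $(p,f)$ shows that every element is a difference of positive ones.

\begin{lem}\label{lem:basis}
For each finite set $\mathcal X\subset H_K$ of positive elements there are positive $g_0,\ldots,g_r\in H_K$, linearly independent over $\Z[t]$, such that each $x\in\mathcal X$ is a linear combination of them with all coefficients in $2\N[t]\setminus\{0\}$.
\end{lem}

\begin{proof}
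Choose a partition of $K$ into nonempty clopen sets $U_1,\ldots,U_r$ such that for each $x=(p,f)\in\mathcal X$ the function $f$ has a constant value $f_j$ on $U_j$. Choose a power $M$ of $2$ with $Mf_j>2p$ on $\Sigma$ for all $x$ and $j$.

The finitely many rational functions $y=(Mf_j-2p)/p$ are positive on a neighbourhood of $\Sigma$, outside of which $\sup\delta<1$. Their only possible poles in $[0,\infty]$ are zeros of $\delta$. So if $n$ is large, then all $\delta^nf_j$ lie in $\Lambda$, and all $\delta^ny$ are bounded and strictly larger than $-1$ on $(0,\infty)$. For a sufficiently large power $L$ of $2$ the elements
\[
c_j=p+\delta^n(Mf_j-2p)\quad(j=1,\ldots,r),\qquad c_0=Lp-c_1-\ldots-c_r
\]
of $\Lambda$ are then strictly positive on $(0,\infty)$. With $U_0=\emptyset$ put
\[
g_j=\Big(\frac1L,\ \frac{\delta^{-n}}{M}\chi_{U_j}+\frac{2-\delta^{-n}}{ML}\Big),\qquad j=0,\ldots,r.
\]
These elements are linearly independent, they are positive because $0<\delta^{-n}\le1$ on $\Sigma$, and $x=\sum_jc_jg_j$.

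By the theorem of Poincar\'e and P\'olya \cite[Section 2.24]{HLP}, a polynomial which is strictly positive on $(0,\infty)$ has nonnegative coefficients after multiplication by a high power of $1+t$. Hence $(2t(1+t))^mc_j\in2\N[t]$ for all $x$ and $j$ if $m$ is large. It remains to divide the $g_j$ by $(2t(1+t))^m$.
\end{proof}

Starting from $G_1=\{(1,1)\}$, we use the lemma to choose finite linearly independent sets $G_n$ of positive elements such that $G_n$ is expressed in terms of $G_{n+1}$ by a matrix $P_n$ with entries in $2\N[t]\setminus\{0\}$, and such that every positive element lies in the $\N[t]$-span of some $G_n$. Then
\begin{equation}\label{eq:H}
H_K=\varinjlim(\Z[t]^{G_n},P_n).
\end{equation}

For a vector $r$ of positive integers write $B(r)=\bigoplus_jM_{r_j}(B)$, with $B$ as in Example~\ref{BD}. A matrix $P$ with entries in $2\N[t]\setminus\{0\}$ determines a unital regular embedding
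\[
\varphi_P:B(r)\longrightarrow B(P(1)r)
\]
as follows. The $i$th component of $\varphi_P((b_j)_j)$ is block diagonal, and each term $2mt^l$ of $P_{ij}$ contributes $m$ copies of $\rho_{3^l}(b_j)$ and $m$ copies of $\rho_{-3^l}(b_j)$. Up to conjugation by permutation matrices, $\varphi_P$ is well defined and $\varphi_{P'}\varphi_P=\varphi_{P'P}$. Put $r_1=1$ and $r_{n+1}=P_n(1)r_n$, and let $(D_K\subset A_K)$ be the inductive limit of the pairs $B(r_n)$ under the maps $\varphi_{P_n}$.

\begin{prop}\label{prop:AK}
$(D_K\subset A_K)$ is a Cantor pair of diagonal dimension one, and $A_K\cong\CAR$. Up to isomorphism the pair only depends on the homeomorphism type of $K$. The choices can be made so that the family is Borel.
\end{prop}

\begin{proof}
By Remark~\ref{facts}(ii) the diagonal dimension is at most one. The algebra $D_K$ is generated by projections and has no minimal ones. The full group contains an element of infinite order, coming from $u\in B$. By Remark~\ref{facts}(iii) and Lemma~\ref{lem:full} this does not happen in dimension zero.

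Since $B$ is simple and all entries of the $P_n$ are nonzero, $A_K$ is simple. The connecting maps vanish on $K_1$ and induce $P_n(1)$ on $K_0$. As $t-1$ is invertible in $\Lambda'$, we get from \eqref{eq:H}
\[
K_0(A_K)=H_K/(t-1)H_K=\Lambda/(t-1)\Lambda=\Z[\tfrac12],
\]
with the unit corresponding to $1$. Traces on $B(r_n)$, hence on $A_K$, are determined by their values on $K_0$, so $A_K$ has a unique tracial state. Remark~\ref{facts}(iv) gives $A_K\cong\CAR$.

A homeomorphism $K\cong K'$ identifies the modules, their positive elements and $(1,1)$. So for the second statement it suffices to compare two choices $(G_n)$ and $(G_n')$ in $H_K$. Each $G_n$ is expressed in terms of some $G'_m$ by a matrix $Q$ with entries in $2\N[t]\setminus\{0\}$, and conversely. By linear independence these matrices intertwine subsequences of the two systems \eqref{eq:H}, and $Q(1)r_n=r_m'$. After conjugating them successively by permutation matrices, the maps $\varphi_Q$ intertwine the two systems of pairs exactly.

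Finally, enumerate the module of the whole Cantor set, which maps onto each $H_K$, and always make the first admissible choice. Whether a choice is admissible only depends on which members of a finite clopen partition meet $K$. This gives a Borel family.
\end{proof}

Next we recover $K$ from the pair.

\begin{defn}
A \emph{speed} on a Cantor pair is a conjugation invariant function $\ell:\Gamma(D\subset A)\to[0,\infty)$ such that $\ell(g^m)=|m|\ell(g)$ for $m\in\Z$, and $\ell(gh)=\ell(g)+\ell(h)$ whenever $g$ and $h$ have disjoint supports. The speeds form a convex cone, which we equip with the topology of pointwise convergence.
\end{defn}

\begin{prop}\label{prop:speed}
The cone of speeds on $(D_K\subset A_K)$ is affinely homeomorphic to the cone of finite positive measures on the disjoint union $K\sqcup\{*\}$.
\end{prop}

\begin{proof}
First consider $M_r(B)$. Its full group consists of the homeomorphisms $g$ of $\Omega\times\{1,\ldots,r\}$ which are locally of the form $(x,i)\mapsto(x+d_g(x,i),i')$, with $d_g$ locally constant and integer valued. Let $\tau$ be translation by $1$ on $\Omega\times\{1\}$. For $N=2^n$ and a \emph{cell} $c=(a+N\Omega)\times\{i\}$, let $\tau_c$ be translation by $N$ on $c$. All these maps are the identity elsewhere. For fixed $N$ the $\tau_c$ are mutually conjugate, and $\tau^N$ is a product of $N$ of them with disjoint supports. So $\ell(\tau_c)=\ell(\tau)$ for each speed $\ell$.

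If $N$ is large, a given $g$ permutes the cells by translations, so some power $g^m$ has the form $\prod_c\tau_c^{m_c}$. Hence
\[
\ell(g)=\frac{\ell(\tau)}{m}\sum\nolimits_c|m_c|=\ell(\tau)\lim_{k\to\infty}\frac1k\sum\nolimits_i\int_\Omega|d_{g^k}(x,i)|\,dx,
\]
where $dx$ is normalised Haar measure. Conversely, the limit on the right defines a speed. It is conjugation invariant because elements of the full group preserve the measure and have bounded displacement. It follows that speeds on $B(r)$ correspond bijectively to tuples $(\ell(\tau_j))_j$ of nonnegative reals, one for each summand.

By Lemma~\ref{lem:full}, the full group of $(D_K\subset A_K)$ is the increasing union of the full groups of the $B(r_n)$. The inclusions pull back supports, so a speed on the limit is the same as a compatible sequence of speeds. Since $\rho_{\pm3^l}(u)=u^{\pm3^l}$, compatibility with $\varphi_P$ means that $\ell(\tau_j)=\sum_iP_{ij}(3)\ell(\tau_i')$, where the $\tau_i'$ belong to the next stage. By \eqref{eq:H}, speeds on the limit therefore correspond to additive maps $\omega:H_K\to\R$ which are nonnegative on positive elements and satisfy $\omega(tx)=3\omega(x)$. The topology is again that of pointwise convergence.

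The last condition forces
\[
\omega(p,f)=a\,p(3)+\int_Kf(k)(3)\,d\mu(k)
\]
for a real number $a$ and a finitely additive real valued function $\mu$ on the clopen sets. Evaluating at the positive elements $(1,2^{-m})$ and $(2^{-m},\chi_U+2^{-m})$ shows that $a\ge0$ and $\mu\ge0$. Conversely, each such pair $(a,\mu)$ gives a positive functional, since $3\in\Sigma$.
\end{proof}

\begin{defn}\label{def:K}
A functor $F$ from Cantor pairs and (not necessarily unital) regular $^*$-homomorphisms to abelian groups is \emph{K-theoretic} if
\begin{enumerate}
\item $F(\varphi+\psi)=F(\varphi)+F(\psi)$ when $\varphi$ and $\psi$ have orthogonal ranges,
\item the corner embeddings $A\to M_n(A)$ induce isomorphisms,
\item $F$ commutes with sequential inductive limits along unital regular embeddings,
\item conjugation by a unitary normaliser induces the identity.
\end{enumerate}
\end{defn}

The models for this definition are K-theory of the ambient algebra, with or without coefficients, and homology of the underlying groupoid. We ask neither for homotopy invariance nor for exactness.

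\begin{proof}[Proof of Theorem~\ref{B}]
Proposition~\ref{prop:AK} and Lemma~\ref{lem:borel} provide the family and one implication of (i). Suppose $D_K$ and $D_{K'}$ are conjugate. Passing to the spaces of extreme rays in Proposition~\ref{prop:speed} gives a homeomorphism $K\sqcup\{*\}\cong K'\sqcup\{*\}$. After composing it with a transposition of two isolated points we may assume that it preserves $*$. So $K\cong K'$.

For (ii), let $F$ be K-theoretic. Make $F(B)$ a $\Z[t]$-module via $t=F(\rho_3)$, and put $\beta=F(\rho_{-1})$. For a matrix $P$ over $2\Z[t]$ let $\widehat P=(P/2)(1+\beta)$, a matrix of endomorphisms of $F(B)$. Since $(1+\beta)^2=2(1+\beta)$, the assignment $P\mapsto\widehat P$ is multiplicative. Conditions (1), (2) and (4) identify $F(B(r_n))$ with $F(B)^{G_n}$ and $F(\varphi_{P_n})$ with $\widehat P_n$, so by (3)
\begin{equation}\label{eq:F}
F(D_K\subset A_K)=\varinjlim(F(B)^{G_n},\widehat P_n).
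\end{equation}
The group $C(K,\Z)$ is free of countably infinite rank, with a basis containing $1$. So $H_K=\Lambda\oplus(\Lambda'\otimes C(K,\Z))$ does not depend on $K$ as a $\Z[t]$-module with distinguished element $(1,1)$. An isomorphism $H_K\cong H_{K'}$ is given by matrices $Q$ over $\Z[t]$ which intertwine subsequences of the systems \eqref{eq:H}. After composing with one more connecting matrix their entries lie in $2\Z[t]$. Then the $\widehat Q$ intertwine the systems \eqref{eq:F}.
\end{proof}

\begin{rem}
The isomorphisms just constructed are natural in $F$, so they respect all natural operations between K-theoretic functors.

The map $K_0(D_K)\to K_0(\CAR)$, which is not covered by Definition~\ref{def:K}, does not distinguish the pairs either. By the formula for the $g_j$, the trace of each cell is a power of $1/2$, and each cell splits into two cells of equal trace. So $D_K$ is generated by a refining sequence of partitions of unity, each consisting of a power of $2$ many projections of equal trace. It is therefore isomorphic to the standard diagonal in a trace preserving way.
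\end{rem}

\section{One-dimensional continua}
\label{sec:fans}

\noindent
In this section we encode arbitrary compact metrisable spaces in one-dimensional ones, and we prove Theorem~\ref{D}. The point is that the code must not depend on any choices, up to homeomorphism.

Let $\Ca$ be the Cantor set and $Q$ the Hilbert cube. Let
\[
T=(\Ca\times[-\infty,\infty])/(\Ca\times\{-\infty\})
\]
be the Cantor fan, with vertex $v$. We write $\vee$ and $\wedge$ for pointwise maxima and minima. All partitions of clopen sets are finite and consist of nonempty clopen sets.

\begin{defn}
Let $K$ be a nonempty compact metrisable space. A \emph{$K$-profile} $\phi$ assigns to each nonempty clopen $U\subset\Ca$ a function $\phi_U\in C(K,\R)$, such that $\phi_{U\cup U'}=\phi_U\vee\phi_{U'}$. It is \emph{rich} if, whenever $\phi_U=f_1\vee\ldots\vee f_n$ with $f_j\in C(K,\R)$, and $\e>0$, there is a partition $U=U_1\sqcup\ldots\sqcup U_n$ with $\|\phi_{U_j}-f_j\|<\e$ for all $j$.
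\end{defn}

For a profile put $\phi(c,k)=\inf_{U\ni c}\phi_U(k)\in[-\infty,\infty)$. This is upper semicontinuous in $c$, and
\begin{equation}\label{eq:max}
\phi_U(k)=\max_{c\in U}\phi(c,k),
\end{equation}
as one sees by passing to smaller and smaller pieces of $U$ with the same value at $k$.

\begin{lem}\label{lem:exist}
There is a rich $Q$-profile. Its restriction to any nonempty closed $K\subset Q$ is a rich $K$-profile.
\end{lem}

\begin{proof}
We construct $\Ca$ as an inverse limit of finite sets, and the profile along with it, starting from $\phi_\Ca=0$. A task consists of a set $U$ defined at some stage and a tuple $(p_1,\ldots,p_n)$ from a fixed countable dense subset of $C(Q,\R)$. To carry it out at a later stage, put
\begin{equation}\label{eq:adjust}
f_j=p_j+\phi_U-(p_1\vee\ldots\vee p_n),
\end{equation}
so that $\bigvee_jf_j=\phi_U$. Split each current atom $W\subset U$ into new atoms $W_1,\ldots,W_n$, and set $\phi_{W_j}=\phi_W\wedge f_j$. By distributivity $\bigvee_j\phi_{W_j}=\phi_W$, and the sets $U_j=\bigcup_WW_j$ satisfy $\phi_{U_j}=f_j$. Each stage creates countably many tasks, so we can arrange to carry out all of them. Every atom is eventually split, so the limit is a Cantor set. The profile is rich since the tuples \eqref{eq:adjust} are dense among those with maximum $\phi_U$.

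Given a decomposition of $\phi_U|_K$, extend its members to functions $p_j$ on $Q$. Then \eqref{eq:adjust} is a decomposition of $\phi_U$ extending the given one. This proves the second statement.
\end{proof}

\begin{prop}\label{prop:unique}
If $\phi$ and $\psi$ are rich $K$-profiles, then there are a homeomorphism $h$ of $\Ca$ and $\lambda\in C(\Ca,\R)$ such that
\[
\psi(h(c),k)=\phi(c,k)+\lambda(c)\qquad\text{for all }c\in\Ca,\ k\in K.
\]
\end{prop}

\begin{proof}
For a locally constant $\lambda:\Ca\to\R$ define a profile by $\phi^\lambda_U=\bigvee_a(\phi_{U_a}+a)$, where $a$ runs over $\lambda(U)$ and $U_a=U\cap\lambda^{-1}(a)$. It is again rich. Indeed, if $\phi_U^\lambda=\bigvee_jf_j$, apply richness of $\phi$ to the decompositions $\phi_{U_a}=\bigvee_j(\phi_{U_a}\wedge(f_j-a))$, and take the union over $a$ of the $j$th pieces.

An \emph{$\eta$-matching} consists of a locally constant $\lambda$ and a bijection $U\mapsto U'$ between two partitions of $\Ca$ such that $\|\phi_U^\lambda-\psi_{U'}\|<\eta$ for all $U$. For large $\eta$, the trivial partitions and $\lambda=0$ form one. We can improve an $\eta$-matching in two ways.

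\underline{Step 1.} We can refine the partitions, keeping $\lambda$ and $\eta$. Given a partition $U=\bigsqcup_jU_j$, the functions $f_j=\phi^\lambda_{U_j}+\psi_{U'}-\phi_U^\lambda$ have maximum $\psi_{U'}$ and satisfy $\|f_j-\phi^\lambda_{U_j}\|<\eta$. As $\psi$ is rich, there is a partition $U'=\bigsqcup_jU_j'$ with $\|\phi^\lambda_{U_j}-\psi_{U_j'}\|<\eta$. The same works with the roles of $\phi^\lambda$ and $\psi$ exchanged. So both partitions can be made as fine as we wish.

\underline{Step 2.} We can replace $\eta$ by $\eta/2$, keeping the partitions and changing $\lambda$ by at most $\eta$. For each $U$ we have $\phi^\lambda_U=\phi^\lambda_U\vee(\psi_{U'}-\eta)$. So there is a partition $U=U_1\sqcup U_2$ with
\[
\|\phi^\lambda_{U_1}-\phi_U^\lambda\|<\eta/2,\qquad\|\phi^\lambda_{U_2}-(\psi_{U'}-\eta)\|<\eta/2.
\]
Put $\lambda'=\lambda-\eta$ on $U_1$ and $\lambda'=\lambda+\eta$ on $U_2$. Then $\phi_U^{\lambda'}$ has distance less than $\eta/2$ from $(\phi^\lambda_U-\eta)\vee\psi_{U'}=\psi_{U'}$.

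Alternating the two steps gives a sequence of matchings whose bijections define a homeomorphism $h$, and whose functions $\lambda_n$ converge uniformly to some $\lambda$. For every $U$ which occurs in one of the partitions we have $\phi_U^{\lambda_n}\to\psi_{h(U)}$. By \eqref{eq:max} this means
\[
\psi_{h(U)}(k)=\max_{c\in U}\big(\phi(c,k)+\lambda(c)\big).
\]
Now let $U$ shrink to a point and use upper semicontinuity.
\end{proof}

A \emph{subfan} is a closed subset of $T$ which with each point $(c,t)$ contains all $(c,s)$ with $s\le t$.

\begin{thm}\label{thm:fans}
There is a continuous family $(T_k)_{k\in Q}$ of subfans of $T$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item $T_k\not\subset T_{k'}$ whenever $k\ne k'$,
\item for each homeomorphism $g:K\to K'$ between nonempty closed subsets of $Q$ there is a homeomorphism $\Theta$ of $T$ which fixes $v$ and satisfies $\Theta(T_k)=T_{g(k)}$ for all $k\in K$.
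\end{enumerate}
\end{thm}

\begin{proof}
Let $\phi$ be a rich $Q$-profile and put $T_k=\{(c,t)\mid t\le\phi(c,k)\}$. For a partition $\mathcal U$ of $\Ca$, the set $\bigcup_{U\in\mathcal U}U\times[-\infty,\phi_U(k)]$ depends continuously on $k$. By \eqref{eq:max} it converges to $T_k$, uniformly in $k$, as the mesh of $\mathcal U$ tends to zero. So the family is continuous.

If $k\ne k'$, choose $f\le\phi_\Ca$ with $f(k)>f(k')$. Richness applied to $\phi_\Ca=\phi_\Ca\vee f$ gives a set $U$ with $\phi_U(k)>\phi_U(k')$, and (i) follows from \eqref{eq:max}. For (ii), apply Proposition~\ref{prop:unique} to the rich $K$-profiles $\phi_U|_K$ and $\phi_U\circ g$, and put $\Theta(c,t)=(h(c),t+\lambda(c))$.
\end{proof}

We now make the family $(T_k)_{k\in K}$ visible by attaching arcs which accumulate on its members. Codings by accumulating sequences of this kind also appear in \cite{Zie}.

Let $\Pi$ be the Polish space of paths $\gamma:[0,1]\to T$ with $\gamma(0)=v$, in the uniform metric. Fix a sequence $(\gamma_n)_{n\in\N}$ in $\Pi$ whose even and odd subsequences both cluster at every point. For $I\subset\N$ let $S_I$ be the \Cs-algebra of all tuples $(f,(g_n)_n)$ with $f\in C(T)$ and $g_n\in C([0,1],M_2)$ such that
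\[
g_n(0)=f(v)1_2,\qquad\|g_n-(f\circ\gamma_n)1_2\|\to0,\qquad g_n\text{ is diagonal for }n\notin I.
\]
The algebra $S_\emptyset$ is abelian, and we call its spectrum $Y$. It consists of $T$ together with two \emph{whiskers} for each $n$. The whiskers are open subsets homeomorphic to $(0,1]$ and attached at $v$, and their uniform distance from $\gamma_n$ tends to zero. So $Y$ is a continuum, and it is one-dimensional by the countable sum theorem. Let $L_I\subset Y$ be the union of the whiskers with index in $I$.

For a nonempty closed $K\subset Q$ let $\Pi_K$ be the closed set of paths whose image lies in $T_k$ for some $k\in K$. We say that $I$ \emph{codes} $K$ if $I$ consists of even numbers, $\mathrm{dist}(\gamma_n,\Pi_K)\to0$ along $I$, and $(\gamma_n)_{n\in I}$ clusters at every point of $\Pi_K$.

\begin{prop}\label{prop:code}
There is a Borel map $K\mapsto I(K)$ such that $I(K)$ codes $K$. If $I$ codes $K$ and $I'$ codes $K'$, the following are equivalent:
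\begin{enumerate}[label=\rm(\roman*)]
\item $K$ and $K'$ are homeomorphic.
\item There are a homeomorphism $\Theta$ of $T$ and a permutation $\sigma$ of $\N$ with $\sigma(I)=I'$ such that $(f,(g_n)_n)\mapsto(f\circ\Theta,(g_{\sigma(n)})_n)$ is an automorphism of $S_\N$.
\item There is a homeomorphism $T\cup L_I\to T\cup L_{I'}$ which maps $L_I$ onto $L_{I'}$.
\end{enumerate}
\end{prop}

\begin{proof}
A path in $T_k$ makes only finitely many excursions from $v$ which leave a given neighbourhood of $v$, and each of them stays in one leg of $T$. If $k'$ is close to $k$, we can move these excursions to nearby legs of $T_{k'}$, truncating them slightly, and replace the remaining ones by constants. This gives a nearby path in $T_{k'}$. Hence the set of those $K$ for which $\Pi_K$ meets a given open set is open. By the Kuratowski--Ryll-Nardzewski theorem there are Borel maps $\eta_m$ such that $(\eta_m(K))_m$ is dense in $\Pi_K$, and we may repeat each of them infinitely often. Let $I(K)=\{n_1<n_2<\ldots\}$, where $n_m$ is the least even number larger than $n_{m-1}$ with $d(\gamma_{n_m},\eta_m(K))<1/m$.

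(i) $\Longrightarrow$ (ii): Take $\Theta$ from Theorem~\ref{thm:fans}. Composition with $\Theta$ is a uniformly continuous homeomorphism of $\Pi$ which maps $\Pi_K$ onto $\Pi_{K'}$. So the sequences $(\Theta\gamma_n)_{n\in I}$ and $(\gamma_n)_{n\in I'}$ both approach $\Pi_{K'}$ and cluster at each of its points. Match them back and forth: in the $m$th step, pair the first unused term $\gamma$ of one sequence with an unused term of the other at distance less than $\mathrm{dist}(\gamma,\Pi_{K'})+1/m$. Do the same for the complements of $I$ and $I'$, with $\Pi$ in place of $\Pi_{K'}$. The resulting permutation satisfies $d(\Theta\gamma_n,\gamma_{\sigma(n)})\to0$, which gives (ii).

(ii) $\Longrightarrow$ (iii): The automorphism preserves $S_\emptyset$, and the induced homeomorphism of $Y$ preserves $T$ and maps $L_I$ onto $L_{I'}$.

(iii) $\Longrightarrow$ (i): The components of $L_I$ are the whiskers with index in $I$. Let $\mathcal Z$ be the set of cluster points of their closures in the hyperspace of $T\cup L_I$. It is the closure of the set of images of paths in $\Pi_K$. By continuity and compactness, every member of $\mathcal Z$ is contained in some $T_k$ with $k\in K$. Each such $T_k$ belongs to $\mathcal Z$, being a limit of its subfans with finitely many legs. By Theorem~\ref{thm:fans}(i), the maximal members of $\mathcal Z$ are precisely the $T_k$ with $k\in K$, and they form a space homeomorphic to $K$.
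\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Embed $Y$ into $\R^3$, which is possible since it is one-dimensional. Then $K\mapsto T\cup L_{I(K)}$ is a Borel map to one-dimensional continua in $\R^3$. In $T\cup L_I$, the points of $L_I$ are precisely those having a neighbourhood which is an arc, because every nonempty open subset of $T$ contains uncountably many disjoint arcs. So by Proposition~\ref{prop:code} our map reduces homeomorphism of nonempty closed subsets of $Q$ to homeomorphism of these continua. The former is bireducible with a complete orbit equivalence relation by \cite{Zie}, and the latter is a special case of it.
\end{proof}

\section{Maximal complexity}
\label{sec:complete}

\noindent
We now turn the pairs $(C(Y)\subset S_I)$ into diagonals of $\CAR$ and prove Theorem~\ref{C}. Again the main point is to make sure that the outcome does not depend on our choices.

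Let $S_I^{(m)}\subset S_I$ consist of the tuples with $g_n=(f\circ\gamma_n)1_2$ for $n>m$. These subalgebras increase, their union is dense, and the inclusions between them are regular. Each of them is the unitisation of a finite direct sum of the cones $C_0(T\setminus\{v\})$, $C_0((0,1],M_2)$ and $C_0((0,1],\C^2)$. Hence the unital inclusion $\C\subset S_I$ is an isomorphism in K-theory, and $\ddim(C(Y)\subset S_I)\le1$ by Remark~\ref{facts}(ii).

An \emph{evaluation} is a finite direct sum of representations of $S_\N$ of the form
\[
\ev_x(f,(g_n)_n)=f(x),\qquad\ev_{n,s}(f,(g_j)_j)=g_n(s).
\]
For an evaluation $\sigma$ of dimension $r$, amplifying $b\mapsto\mathrm{diag}(b,\sigma(b))$ gives a unital regular embedding $M_a(S_I)\to M_{a(1+r)}(S_I)$. These maps and their conjugates by permutation matrices will be called \emph{standard}. They are closed under composition: up to a permutation,
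\begin{equation}\label{eq:compose}
(\id\oplus\sigma)\circ(\id\oplus\nu)=\id\oplus\sigma\oplus\nu^{\oplus(1+r)}.
\end{equation}

\begin{defn}
Let $\mathcal F\subset S_\N$ be finite and $\e>0$. An evaluation $\nu$ is \emph{$(\mathcal F,\e)$-absorbing} if for any evaluations $\sigma,\sigma'$ of the same dimension $r$, the representations $\sigma\oplus\nu^{\oplus r}$ and $\sigma'\oplus\nu^{\oplus r}$ agree on $\mathcal F$ within $\e$ after conjugation by a permutation matrix.

A sequence $(\nu_m)$ of nonzero evaluations is \emph{absorbing} if each $1+\dim\nu_m$ is a power of $2$, and if for every $(\mathcal F,\e)$ all but finitely many $\nu_m$ are $(\mathcal F,\e)$-absorbing.
\end{defn}

\begin{lem}\label{lem:absorb}
There is an absorbing sequence $(\nu_m)$ such that for each nonzero $b\in S_\N$ we have $\nu_m(b)\neq0$ for all large $m$.
\end{lem}

\begin{proof}
Adding summands to an $(\mathcal F,\e)$-absorbing evaluation does no harm, and evaluations separate the points of $S_\N$. By separability it thus suffices to find one $(\mathcal F,\e)$-absorbing $\nu$, and we may assume $\mathcal F\subset S_\N^{(m)}$ for some $m$.

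On $S_\N^{(m)}$ every evaluation is a sum of representations $\ev_x$ and $\ev_{n,s}$ with $n\le m$. These form a compact family, and each is joined within it by a path to $\ev_v$ or to $\ev_{n,0}=\ev_v\oplus\ev_v$. Choose a finite subset which is $\e/2$-dense on $\mathcal F$. For each member $\pi_0$ of it choose a chain $\pi_0,\ldots,\pi_k=\ev_v^{\oplus\dim\pi_0}$ whose consecutive terms agree on $\mathcal F$ within $\e/2$. Let $\nu$ be the sum of all terms of all these chains.

If $\pi$ is within $\e/2$ of $\pi_0$, then $\pi\oplus\pi_0\oplus\ldots\oplus\pi_k$ is within $\e/2$ of $\pi_0\oplus\ldots\oplus\pi_k\oplus\pi_k$. So up to a permutation, $\pi\oplus\nu$ is within $\e/2$ of $\ev_v^{\oplus\dim\pi}\oplus\nu$. Using a separate copy of $\nu$ for each summand, we see that both $\sigma\oplus\nu^{\oplus r}$ and $\sigma'\oplus\nu^{\oplus r}$ are within $\e/2$ of $\ev_v^{\oplus r}\oplus\nu^{\oplus r}$ on $\mathcal F$, up to permutations.
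\end{proof}

For an absorbing sequence put $a_1=1$ and $a_{m+1}=a_m(1+\dim\nu_m)$. Let $A_m=M_{a_m}(S_I)$, let $\varphi_m:A_m\to A_{m+1}$ be the standard map given by $\nu_m$, and write $\varphi_{m,m'}:A_m\to A_{m'}$ for the compositions.

\begin{prop}\label{prop:indep}
Up to isomorphism, the inductive limit of the pairs $A_m$ does not depend on the absorbing sequence.
\end{prop}

\begin{proof}
We first observe:
\begin{itemize}
\item[$(*)$] For each finite $\mathcal G\subset A_m$ and $\e>0$ there is $m'>m$ such that for any standard maps $\gamma,\gamma'$ from $A_{m'}$ to the same algebra, $\gamma\varphi_{m,m'}$ and $\gamma'\varphi_{m,m'}$ agree on $\mathcal G$ within $\e$ up to a permutation.
\end{itemize}
Indeed, let $\mathcal F$ be the set of matrix entries of $\mathcal G$, choose $l\ge m$ such that $\nu_l$ is $(\mathcal F,\e/a_m^2)$-absorbing, and put $m'=l+1$. For $b\in\mathcal G$, the element $\varphi_{m,l}(b)$ is the direct sum of $b$ and a scalar matrix. So $(*)$ follows from \eqref{eq:compose} with $\nu=\nu_l$.

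Let $(A_n',\varphi_n')$ be the system given by another absorbing sequence. All matrix sizes are powers of $2$, so there are standard maps from any stage of either system to all sufficiently late stages of the other. Given $\mathcal G\subset A_m$ and $\e$, take $m'$ from $(*)$ and put $\alpha=\gamma\varphi_{m,m'}:A_m\to A_n'$ for some standard $\gamma$. Given $\mathcal G'\subset A_n'$ and $\e'$, take $n'$ from $(*)$ for the second system and put $\beta=\gamma'\varphi'_{n,n'}:A_n'\to A_{m''}$ for some standard $\gamma'$ and some $m''>m'$. Now $\beta\gamma$ and $\varphi_{m',m''}$ are both standard. By $(*)$, after adjusting $\gamma'$ by a permutation, $\beta\alpha$ agrees with $\varphi_{m,m''}$ on $\mathcal G$ within $\e$. The map $\beta$ has the same form as $\alpha$, so we can continue with the roles of the systems exchanged.

Each finite set is chosen after all preceding maps. With summable tolerances and exhausting finite sets we therefore obtain an approximate intertwining in the sense of Elliott; see \cite[Section 2.3]{Ror}. It induces mutually inverse isomorphisms of the limits. Both map the diagonal into the diagonal, as all maps involved do.
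\end{proof}

From now on we fix $(\nu_m)$ as in Lemma~\ref{lem:absorb} and denote the limit by $(E\subset A_I)$. The algebras $A_I$ all lie in $A_\N$, and the subalgebra $E$ is the same for all $I$.

\begin{prop}\label{prop:AI}
The $(E\subset A_I)$ form a Borel family of pairs of diagonal dimension one, and $A_I\cong\CAR$. If $(E\subset A_I)\cong(E\subset A_{I'})$, then there is a homeomorphism of $Y$ which maps $L_I$ onto $L_{I'}$.
\end{prop}

\begin{proof}
The diagonal dimension is at most one by Remark~\ref{facts}(ii). The image of a nonzero element of $A_m$ in a late stage has a nonzero scalar matrix as a direct summand, hence is full. So $A_I$ is simple. The relative size $a_m/a_{m'}$ of the non-scalar summand of $\varphi_{m,m'}$ tends to zero, so $A_I$ has a unique tracial state. Since $S_I$ has the K-theory of $\C$, Remark~\ref{facts}(iv) gives $A_I\cong\CAR$. Inside $A_\N$, the algebra $A_I$ is generated by $A_\emptyset$ together with one fixed countable set for each $n\in I$. So the family is Borel.

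The spectrum of the diagonal of $A_m$ is $Y\times\prod_{l<m}\{0,\ldots,\dim\nu_l\}$. The map dual to $\varphi_m$ sends $(y,w,0)$ to $(y,w)$, and for $j\ne0$ it sends $(y,w,j)$ to $(y_{m,j},w)$ with $y_{m,j}$ independent of $y$. So the spectrum of $E$ maps onto the Cantor set $\prod_l\{0,\ldots,\dim\nu_l\}$. The fibre over $w$ is a copy of $Y$ if $w$ is eventually zero, and a point otherwise. In particular the spectrum is not zero-dimensional, so the diagonal dimension is one. Moreover, these copies of $Y$ are precisely the components with more than one point.

Fix such a copy, with $w_l=0$ for $l\ge m_0$. For $y\in Y$ let $\omega_y$ be the unique extension of $y$ to a pure state of $S_I$. For $y\ne y'$, the states $\omega_y$ and $\omega_{y'}$ are unitarily equivalent if and only if $y$ and $y'$ are corresponding points on the two whiskers with some index $n\in I$. On $A_m$, $m\ge m_0$, apply $\omega_y$ to the diagonal entry indexed by $(w_l)_{l<m}$. These pure states are compatible, and they define the unique extension $\tilde\omega_y$ to $A_I$ of the point $y$ of our component.

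If $\omega_{y'}=\omega_y\circ\mathrm{Ad}\,z$ for a unitary $z\in S_I$, then $1_{a_{m_0}}\otimes z\in A_{m_0}$ implements an equivalence between $\tilde\omega_y$ and $\tilde\omega_{y'}$. Conversely, suppose the latter are equivalent. Approximating the implementing unitary gives a unitary $z$ in some $A_m$, $m\ge m_0$, with $\|\tilde\omega_{y'}-\tilde\omega_y\circ\mathrm{Ad}\,z\|<2$. Pure states at distance less than $2$ are equivalent, so the restrictions to $A_m$ are equivalent, and hence so are $\omega_y$ and $\omega_{y'}$.

Thus $L_I$ is the set of those points of the component whose state is equivalent to that of another point of the same component. An isomorphism of pairs preserves components and equivalence of pure states, which proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Apply Lemma~\ref{lem:borel} to the family $(E\subset A_{I(K)})$, and let $E_K\subset\CAR$ be the image of $E$. Write $I=I(K)$ and $I'=I(K')$. If $E_K$ and $E_{K'}$ are conjugate, then $K\cong K'$ by Propositions~\ref{prop:AI} and~\ref{prop:code}.

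Conversely, let $K\cong K'$ and let $\theta$ be the automorphism of $S_\N$ from Proposition~\ref{prop:code}(ii). It maps $S_{I'}$ onto $S_I$ and preserves $C(Y)$, and composition with $\theta$ permutes the evaluations. So $(\nu_m\circ\theta)$ is an absorbing sequence, and $\theta$ identifies the system which it defines over $S_{I'}$ with the system defined by $(\nu_m)$ over $S_I$. By Proposition~\ref{prop:indep}, $(E\subset A_I)\cong(E\subset A_{I'})$.

By \cite{Zie}, every orbit equivalence relation of a Polish group action therefore reduces to conjugacy of the $E_K$. On the other hand, conjugacy is itself induced by a Borel action of $\mathrm{Aut}(\CAR)$.
\end{proof}

\section{Further examples}
\label{sec:further}

\noindent
The arguments which distinguish our diagonals in Sections~\ref{sec:twists} and~\ref{sec:complete} are not affected by tensoring with a Cantor pair. This takes us beyond the CAR algebra, and beyond the stably finite case.

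\begin{cor}\label{cor:tensor}
Let $(D\subset A)$ be a Cantor pair of finite diagonal dimension. Then the Cantor spectrum diagonals of finite diagonal dimension in $A\otimes\CAR$ are not classifiable by countable structures, and conjugacy of all diagonals of finite diagonal dimension in $A\otimes\CAR$ is a complete orbit equivalence relation.
\end{cor}

\begin{proof}
By Remarks~\ref{facts}(i) and (ii), $D\otimes D_f$ and $D\otimes E_K$ are diagonals of finite diagonal dimension. Since $B_f$ embeds regularly into $(D\otimes D_f\subset A\otimes\CAR)$, Proposition~\ref{prop:meagre} shows that the conjugacy classes in the first family are meagre. They are unions of $P$-orbits, so the proof of Theorem~\ref{A} applies.

In the second family, the components of the spectrum with more than one point are the sets $\{x\}\times Y$. The pure states belonging to such a component have the form $\omega\otimes\tilde\omega_y$ with $\omega$ fixed, and two of them are equivalent precisely when their second factors are. So $K$ is recovered as in Proposition~\ref{prop:AI}.
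\end{proof}

Our results leave the exact complexity in the Cantor case undetermined.

\begin{question}
Is conjugacy of Cantor spectrum diagonals of finite diagonal dimension in $\CAR$ a complete orbit equivalence relation? Are those of dimension one classifiable by countable structures, so that Theorems~\ref{A} and~\ref{B} are both sharp?
\end{question}

\end{document}
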